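\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}

\title{On the variation of topological entropy near homoclinic tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The topological entropy of smooth interval maps is locally constant on an open and dense set. Surface diffeomorphisms can bifurcate persistently, but it has not been known whether their entropy must change when they do, because the bifurcations destroy orbits as well as create them.

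We prove that the entropy of the homoclinic class of a saddle is never locally constant, in the $C^\infty$ topology, at a diffeomorphism for which this saddle has a homoclinic tangency. It follows that every closed surface carries an open set of $C^\infty$ diffeomorphisms on which the topological entropy is nowhere locally constant. The same is true in class $C^r$ for all $r\ge2$. This gives negative answers, in these topologies, to a question of Newhouse and Young from 1983 and to a question of Buzzi and Fisher on entropic stability.
\end{abstract}

Topological entropy is the basic numerical measure of the complexity of a dynamical system, and a great deal is known about its dependence on the system. For $C^\infty$ diffeomorphisms of a closed surface, $f\mapsto\htop(f)$ is continuous \cite{Katok,Yomdin,Newhouse89}. It is constant near every map whose chain recurrent set is hyperbolic. In dimension one hyperbolic maps are dense \cite{KSS}, so the entropy is a kind of devil's staircase, with a plateau arbitrarily close to any given map.

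On surfaces hyperbolicity is not dense: Newhouse \cite{Newhouse79} found open sets in which homoclinic tangencies occur densely. However, entropy is a far coarser invariant than the conjugacy class, and it can remain constant while the dynamics bifurcates. Newhouse and Young \cite{NY} exhibited open sets of non-hyperbolic diffeomorphisms, in higher dimension, whose measures of maximal entropy are all isomorphic to that of one Anosov map. They asked whether something similar holds in general (we follow the formulation in \cite{BF}):
\begin{quote}
\it Does a generic $C^r$ diffeomorphism have finitely many ergodic measures of maximal entropy, and is it almost conjugate to an Axiom A diffeomorphism on the support of each of them?
\end{quote}
An almost conjugacy is a topological conjugacy outside sets that are null for the respective measures of maximal entropy. Later, Buzzi and Fisher \cite{BF} called $f$ \emph{entropically stable} if all nearby maps are Borel conjugate to $f$ outside sets carrying strictly less than the full entropy. They found further non-hyperbolic examples, and asked whether this property is generic.

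For $C^\infty$ surface diffeomorphisms with positive entropy, the finiteness requested by Newhouse and Young is a theorem of Buzzi, Crovisier and Sarig \cite{BCS22}. Now, Axiom A diffeomorphisms have only countably many possible entropies. By continuity and Baire's theorem, a positive answer to the rest of their question, or to that of Buzzi and Fisher, would therefore require a positive answer to the following:
\begin{quote}
\it Is the topological entropy of smooth surface diffeomorphisms locally constant on a dense set?
\end{quote}

Pujals and Sambarino \cite{PS} showed that where the entropy is not locally constant, a $C^1$-small perturbation creates a homoclinic tangency. In the opposite direction, Bronzi and Tahzibi \cite{BT} proved that the entropy varies in the $C^\infty$ topology at a tangency associated with a uniformly hyperbolic basic set of full entropy. This is the closest precedent for our work. Such a basic set can be kept intact while orbits are added to it, but its existence confines the entropy to a countable set of values, and it is not available for a general map in a Newhouse domain. Buzzi, Crovisier and Fisher \cite{BCF} proved that the entropy of conservative $C^1$ diffeomorphisms without a dominated splitting is never locally constant, using perturbations that are small only in the $C^1$ topology.

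The difficulty in higher regularity is that the orbits carrying the entropy may themselves pass through the place where we perturb. They are only non-uniformly hyperbolic, and near a tangency orbits are annihilated as well as created \cite{KKY}. One has to show that the two effects do not cancel.

Our main result, Theorem~\ref{t:Class}, does this for an arbitrary homoclinic tangency, with no assumption on the eigenvalues of the saddle or on the rest of the dynamics. As a consequence, all three questions have a negative answer on every closed surface, for $2\le r\le\infty$ (Corollary~\ref{c:Open}). We arrange that all the orbits which a certain perturbation might destroy waste a time $T$ near a set of zero entropy, while the perturbation opens a shortcut of length $L$, smaller than $T$ by a definite factor. If $h$ is the entropy, the two effects have weights of roughly $e^{-hT}$ and $e^{-hL}$, and the second dominates.

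The estimate on the loss rests on the strong positive recurrence of smooth surface diffeomorphisms, proved in \cite{BCS25}. The construction starts from the flat tangencies of Gonchenko, Turaev and Shilnikov \cite{GTS01,GTS07}. Perturbations along flat tangencies are a familiar source of horseshoes \cite{DN}, and chains of prescribed returns near a tangency appear in \cite{CV}. Our perturbations are neither analytic nor area-preserving, so we make no claim within those categories, or about particular families such as the H\'enon family.

We proceed as follows. Section~\ref{s:Setup} fixes notation and recalls known results, and Section~\ref{s:Results} states the theorems. In Sections~\ref{s:Recurrence} and~\ref{s:Passages} we study the recurrence and the geometry of measures of maximal entropy. In Section~\ref{s:Gain} we deduce that shortcuts increase entropy, and in Section~\ref{s:Construction} we construct them. Two proofs are deferred to the Appendix.

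\section{Homoclinic classes and tangencies}\label{s:Setup}

Throughout, $M$ is a closed surface, smooth means $C^\infty$, $r$ is an integer or $\infty$, and invariant measures are Borel probability measures. A \emph{saddle} is a hyperbolic periodic orbit $O$ whose invariant manifolds $W^s(O)$, $W^u(O)$ are one-dimensional. We use the same letter for its continuation to nearby maps. It has a \emph{homoclinic tangency} if these manifolds meet non-transversally somewhere.

The \emph{homoclinic class} $H(f,O)$ is the closure of the set of transverse intersections of $W^s(O)$ and $W^u(O)$. We write
\[ h(f,O):=\htop\big(f|_{H(f,O)}\big). \]
Two saddles are \emph{related} if the unstable manifold of each meets the stable manifold of the other transversally somewhere. This is a $C^1$-open condition. Related saddles have the same class, which has positive entropy if the saddles are distinct.

An ergodic hyperbolic measure $\mu$ is related to $O$ if the same condition holds between $O$ and the Pesin manifolds of $\mu$-almost every point $z$. In this case $\mu$ is carried by $H(f,O)$. Moreover, by the inclination lemma \cite[Lemma~2.7]{BCS22}, for almost every $z$ the compact arcs of $W^s(z)$ and $W^u(z)$ are $C^1$ limits of arcs of $W^s(O)$ and $W^u(O)$ respectively.

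Given a saddle $O$, let $k$ be twice its period and let $0<\sigma<1<\lambda$ be the eigenvalues of $Df^k$ on $O$. We define the \emph{dissipation ratio} $\rho=\rho(O)$ by $\sigma=\lambda^{-\rho}$. A \emph{linear chart} is a system of smooth coordinates $(x,y)$, centred at a point of $O$ and covering a neighbourhood of $D:=[-2,2]^2$, in which
\begin{equation}\label{eq:Linear}
f^k(x,y)=(\sigma x,\lambda y)\qquad\text{whenever $(x,y)$ and $(\sigma x,\lambda y)$ lie in $D$.}
\end{equation}
The horizontal and vertical axes of $D$ then lie in $W^s(O)$ and $W^u(O)$ respectively. In a linear chart we always write $Q:=[-1,1]^2$.

We will use two classical results on tangencies.

\begin{theorem}\label{t:Tangencies}
Let $O$ be a saddle of $f\in\Diff^\infty(M)$ with a homoclinic tangency.
\begin{enumerate}[a.]
\item {\rm(Newhouse \cite{Newhouse79}; see \cite[Chapter~6]{PT})} For $2\le r\le\infty$, $f$ lies in the closure of an open subset of $\Diff^r(M)$ in which the maps for which $O$ has a homoclinic tangency are dense.
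\item {\rm(Gonchenko--Turaev--Shilnikov \cite{GTS01,GTS07})} For all finite $r$ and $n$, $f$ is a $C^r$ limit of diffeomorphisms for which $O$ has a homoclinic tangency of order at least $n$.
\end{enumerate}
\end{theorem}

Let us say that $O$ has a \emph{band} if $W^s(O)\cap W^u(O)$ contains an arc and $\rho(O)$ is irrational. The following standard consequence of Theorem~\ref{t:Tangencies}b is proved in the Appendix.

\begin{proposition}\label{p:Band}
Let $2\le r<\infty$. If a saddle $O$ of $f\in\Diff^r(M)$ has a homoclinic tangency, then $f$ is a $C^r$ limit of smooth diffeomorphisms for which $O$ has a band.
\end{proposition}

Finally, we need to pass from the entropy of a class to that of the whole map. Let $\Lambda(f):=\lim_{n}\frac1n\log\sup_M\|Df^n\|$, which is also the supremum of the top Lyapunov exponents of the ergodic measures. We say that $f$ has \emph{large entropy in class $C^r$} if $\htop(f)>\Lambda(f)/r$. For $r=\infty$ this just means $\htop(f)>0$.

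\begin{theorem}\label{t:Large}
Let $2\le r\le\infty$ and let $f\in\Diff^r(M)$ have large entropy in class $C^r$.
\begin{enumerate}[a.]
\item {\rm(Burguet \cite{Burguet}; \cite{Katok,Yomdin,Newhouse89} for $r=\infty$)} On a $C^r$ neighbourhood of $f$, all maps have large entropy and $\htop$ is continuous.
\item {\rm(Buzzi--Luo--Yang \cite[Theorems A and D]{BLY})} Suppose that $f$ has a unique measure of maximal entropy, and that it is related to a saddle $O$. Then the same is true of every $g$ that is $C^r$-close to $f$. In particular $\htop(g)=h(g,O)$.
\end{enumerate}
\end{theorem}

\section{Main results}\label{s:Results}

Our main theorem is that every homoclinic tangency is detected by the entropy of its class.

\begin{theorem}\label{t:Class}
Let $O$ be a saddle of $f\in\Diff^\infty(M)$ with a homoclinic tangency. Then $g\mapsto h(g,O)$ is not constant on any $C^\infty$ neighbourhood of $f$.
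\end{theorem}

To say the same of $\htop$ we need a hypothesis, since a separate hyperbolic set of greater entropy would conceal the variation. It is enough that the class in question carry the measure of maximal entropy. We call a function \emph{nowhere locally constant} if it is constant on no non-empty open set.

\begin{theorem}\label{t:Top}
Suppose that $f\in\Diff^\infty(M)$ has positive entropy and a unique measure of maximal entropy, which is related to a saddle with a homoclinic tangency. Then $f$ lies in the closure of an open subset of $\Diff^\infty(M)$ on which $\htop$ is continuous and nowhere locally constant, and in which every map has a unique measure of maximal entropy. The same holds in $\Diff^r(M)$, for any $r\ge2$ such that $f$ has large entropy in class $C^r$.
\end{theorem}

These hypotheses are met by the first tangency of Smale's horseshoe, which gives the following.

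\begin{corollary}\label{c:Open}
For every closed surface $M$ and every $2\le r\le\infty$ there is a non-empty open set $\NN\subset\Diff^r(M)$, consisting of maps with a unique measure of maximal entropy, such that:
\begin{enumerate}[a.]
\item the image under $\htop$ of any non-empty open subset of $\NN$ contains an interval, so no map in $\NN$ is entropically stable;
\item for $g$ in a residual subset of $\NN$ the number $e^{\htop(g)}$ is transcendental, so $g$ is not almost conjugate, on the support of its measure of maximal entropy, to any Axiom A diffeomorphism.
\end{enumerate}
\end{corollary}

Most of the paper is devoted to Theorem~\ref{t:Class}, whose proof has a statistical half and a geometric half. In the first, we show that the measure of maximal entropy of a class supplies of the order of $e^{hn}$ disjoint ways of stretching a small square across itself in $n$ steps (Proposition~\ref{p:Passages}). It gives mass at most $e^{-(h-\eps)T}$ to the orbits that stay near a set of zero entropy for $T$ steps (Proposition~\ref{p:Linger}). Giving up all of these in exchange for one new route of length $L<(1-c)T$, with $c>0$ fixed, therefore increases the entropy (Proposition~\ref{p:Gain}).

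In the second half we produce this situation. We first find a very dissipative saddle in the class, one of whose unstable branches falls into a sink (Proposition~\ref{p:Dissipative}). Along a band of this saddle we then build small boxes, all of whose points fall into the sink except for those in an extremely thin lane. The lane runs exactly along the unstable manifold, so its points have just spent a long time near the saddle. Because the lane is so thin, a $C^r$-small perturbation supported in the box can push into it points that have arrived much more quickly (Proposition~\ref{p:Shortcut}).

\section{Recurrence of the measure of maximal entropy}\label{s:Recurrence}

In this section and the next two, $g$ is a smooth diffeomorphism, $O$ is a saddle of $g$ with a linear chart, and $h:=h(g,O)>0$.

We write $(\Sigma,S)$ for a two-sided Markov shift on a countable alphabet, with points $\bx=(x_i)_{i\in\Z}$. We let $\Sigma^\#$ be the set of sequences in which some symbol occurs infinitely often in the future and some symbol occurs infinitely often in the past.

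\begin{theorem}[Buzzi--Crovisier--Sarig \cite{BCS22,BCS25}, building on \cite{Sarig}]\label{t:Coding}
The class $H(g,O)$ carries a unique invariant measure $\mu$ of entropy $h$. It is ergodic, hyperbolic and related to $O$. There exist an irreducible Markov shift $(\Sigma,S)$, a fully supported $S$-invariant measure $\hat\mu$, and a map $\pi:\Sigma\to M$ with $\pi\circ S=g\circ\pi$ and $\pi_*\hat\mu=\mu$, such that:
\begin{enumerate}[a.]
\item for some $C_\pi>0$ and $\kappa\in(0,1)$, $d(\pi\bx,\pi\by)\le C_\pi\kappa^n$ whenever $x_i=y_i$ for $|i|\le n$;
\item $\pi$ is finite-to-one on $\Sigma^\#$;
\item $\hat\mu[a_0\dots a_n]=\hat\mu[a_0]\,e^{-hn}$ for every admissible word with $a_0=a_n$;
\item for each symbol $a$, $\hat\mu\{\bx:x_0,\dots,x_n\neq a\}$ decays exponentially in $n$.
\end{enumerate}
\end{theorem}

The assertions about $\mu$ are from \cite{BCS22}. By \cite[Theorem~3.15]{BCS25} the class is strongly positively recurrent, and the same paper deduces that it is coded by an irreducible, strongly positively recurrent shift of entropy $h$. The measure $\hat\mu$ is the measure of maximal entropy of this shift. Part~c is the usual formula for that measure \cite{Gurevich}, and part~d expresses strong positive recurrence. Since $\pi$ is continuous and $\hat\mu$ has full support, $\pi(\Sigma)\subset H(g,O)$.

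We call a compact set $Z\subset M$ \emph{negligible} if each of its points converges to a periodic orbit in forward or in backward time. By Poincar\'e recurrence, $\mu(Z)=0$, and every invariant measure carried by $Z$ has zero entropy. Let $Z_\delta$ be the closed $\delta$-neighbourhood of $Z$, and let
\[ Y_T(\delta):=\{z\in M: g^jz\in Z_\delta\text{ for }0\le j<T\}. \]
It is important for us that the exponent in the next estimate is close to $h$.

\begin{proposition}\label{p:Linger}
If $Z$ is negligible and $0<\eps<h$, there exists $\delta>0$ such that $\mu(Y_T(\delta))\le e^{-(h-\eps)T}$ for all large $T$.
\end{proposition}

\begin{proof}
As $g$ is smooth, the metric entropy $\nu\mapsto h_\nu(g)$ is upper semicontinuous \cite{Newhouse89}. By compactness we can thus choose $\delta$ so that every invariant measure carried by $Z_{2\delta}$ has entropy at most $\eps/2$. Suppose that the bound fails for infinitely many $T$, and consider only these $T$.

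Fix a symbol $a$. By Theorem~\ref{t:Coding}d there is an integer $c$ such that, for large $T$, the sequences which avoid $a$ throughout $[-cT,0]$ or throughout $[T,T+cT]$ have measure at most $e^{-hT}$. Hence there are $0\le i,j\le cT$ with
\[ \hat\mu\{\bx\in\pi^{-1}Y_T(\delta):x_{-i}=x_{T+j}=a\}\ \ge\ \frac{e^{-(h-\eps)T}}{2(cT+1)^2}. \]
Put $n=i+T+j$. By Theorem~\ref{t:Coding}c, among the words $x_{-i}\dots x_{T+j-1}$ occurring in this set we can select a finite family $\mathcal W$ with
\begin{equation}\label{eq:Words}
\log\#\mathcal W\ \ge\ hn-(h-\eps)T-O(\log T).
\end{equation}
These words can be concatenated freely. Concatenating them independently and uniformly, and averaging over $n$ shifts, gives an invariant measure on $\Sigma^\#$ of entropy $\frac1n\log\#\mathcal W$. Its projection $\nu_T$ is carried by $H(g,O)$, and has the same entropy by Theorem~\ref{t:Coding}b.

Choose $n_1$ with $C_\pi\kappa^{n_1}\le\delta$. During each word, the projection of a concatenation spends at least $T-2n_1$ consecutive steps in $Z_{2\delta}$. So for every $l$,
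\[ \nu_T\Big(\bigcap_{|s|\le l}g^sZ_{2\delta}\Big)\ \ge\ \frac{T-2n_1-2l}{n}. \]
Pass to a subsequence along which $T/n\to t\ge1/(2c+1)$ and $\nu_T\to\nu$. The sets above are closed, so $\nu$ gives mass at least $t$ to the invariant set $\bigcap_{s\in\Z}g^sZ_{2\delta}$. Since $\nu$ is carried by $H(g,O)$, it follows that
\[ h_\nu(g)\le t\eps/2+(1-t)h. \]
But \eqref{eq:Words} and upper semicontinuity give $h_\nu(g)\ge t\eps+(1-t)h$, a contradiction.
\end{proof}

\section{Passages between rectangles}\label{s:Passages}

We will bound entropy from below with topological horseshoes, in the form of stretching along paths \cite{KY,PZ}. This spares us any derivative estimates on the orbits that we create.

A \emph{rectangle} is a product of two compact intervals in some chart. A path \emph{crosses} a rectangle if it lies in the rectangle and joins its two horizontal sides. Let $R_1,R_2$ be rectangles, let $K\subset R_1$ be compact, and let $f$ be a diffeomorphism. We call $(K,n)$ a \emph{passage} of length $n$ from $R_1$ to $R_2$ for $f$ if every path crossing $R_1$ has a subpath in $K$ whose image under $f^n$ crosses $R_2$. If $(K',n')$ is a passage from $R_2$ to $R_3$, then the \emph{concatenation} $(K\cap f^{-n}K',n+n')$ is a passage from $R_1$ to $R_3$. Passages are \emph{disjoint} if their sets $K$ are.

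The following proposition converts returns of $\hat\mu$ into passages. Its proof combines Theorem~\ref{t:Coding} with Katok's closing argument \cite{Katok}, and is given in the Appendix.

\begin{proposition}\label{p:Passages}
Let $Z$ be negligible and $\delta>0$. There exist coordinates $(v_1,v_2)$ covering a neighbourhood of $[-2,2]^2$, a measurable set $A\subset\Sigma$ with $\hat\mu(A)>0$, and an integer $n_0$, such that:
\begin{enumerate}[a.]
\item the square $R=\{|v_1|,|v_2|\le1\}$ is disjoint from $Z$;
\item $W^s(O)$ contains a graph $v_2=\alpha^s(v_1)$ and $W^u(O)$ contains a graph $v_1=\alpha^u(v_2)$, where $\alpha^s,\alpha^u:[-2,2]\to[-\frac12,\frac12]$ are smooth;
\item if $n\ge n_0$ and $E\subset A\cap S^{-n}A$ is measurable, then $g$ has at least $e^{hn}\hat\mu(E)$ pairwise disjoint passages $(K,n)$ from $R$ to $R$. For each of them $g^nK\subset R$, and there is $\bx\in E$ such that
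\[ d(g^jz,g^j\pi\bx)\le\delta/2\qquad\text{for all }z\in K,\ 0\le j\le n. \]
\end{enumerate}
\end{proposition}

Fix such a square $R$. We next connect it, robustly, with the square $Q$ of the linear chart. In that chart let $Q':=[-2,2]\times[-\frac12,\frac12]$. A path that is uniformly close enough to a path crossing $Q$ has a subpath crossing $Q'$.

\begin{lemma}\label{l:Links}
There exist integers $N_1,N_2$ and a $C^1$-open neighbourhood $\V$ of $g$ such that, for every map in $\V$:
\begin{enumerate}[a.]
\item $(R,N_1)$ is a passage from $R$ to $Q$;
\item $(Q',N_2)$ is a passage from $Q'$ to $R$;
\item $W^u(O)$ contains a path crossing $R$, and $W^s(O)$ meets every path crossing $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part c follows from Proposition~\ref{p:Passages}b and the continuous dependence of compact arcs of invariant manifolds on the map.

For part a, choose $n$ so that $g^n$ sends the graph of $\alpha^s$ into $[-\frac14,\frac14]\times\{0\}$ in the linear chart. The function $y\circ g^n$ vanishes on this graph and has non-zero derivative across it. So for small $\eta$, the strip $R\cap\{|v_2-\alpha^s(v_1)|\le\eta\}$ is sent into $[-\frac12,\frac12]^2$, with $y\ge\eta'$ on the image of one long side and $y\le-\eta'$ on the image of the other, for some $\eta'>0$. Every path crossing $R$ has a subpath in the strip that joins these sides. If $\lambda^j\eta'\ge2$, a further subpath is mapped by $g^{n+kj}$ across $[-\frac12,\frac12]\times[-\frac32,\frac32]$. Any uniformly nearby path has a subpath crossing $Q$, so we can take $N_1=n+kj$.

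For part b, write the graph of $\alpha^u$ as $g^{n}(\{0\}\times I)$, for a new $n$ and an interval $I\subset[-\frac12,\frac12]$. A path crossing $Q'$ has a subpath whose image under $g^{kj}$ crosses $[-2\sigma^j,2\sigma^j]\times I$. For large $j$, the image of the latter path under $g^n$ has a subpath crossing $\{|v_1|\le\frac23,\ |v_2|\le\frac32\}$. Again there is room to spare, and we take $N_2=n+kj$.
\end{proof}

\begin{lemma}\label{l:Horseshoe}
Suppose that a smooth map $\tilde g\in\V$ has $p$ pairwise disjoint passages of length $n$ from $R$ to $R$. Then $\tilde g$ is a $C^\infty$ limit of diffeomorphisms $g'$ with
\[ h(g',O)\ge\frac{\log p}{n+N_1+N_2}. \]
\end{lemma}

\begin{proof}
Let the passages be $(K_i,n)$, and put $n'=n+N_1+N_2$. Every path crossing $R$ has a subpath in $K_i$ whose image under $\tilde g^{n+N_1}$ crosses $Q$. If $g'$ is close to $\tilde g$, the image of this subpath under $(g')^{n+N_1}$ contains a path crossing $Q'$. By Lemma~\ref{l:Links}b, each $(K_i,n')$ is then a passage from $R$ to $R$ for $g'$. By the Kupka--Smale theorem we may choose $g'$ so that all intersections of $W^s(O)$ and $W^u(O)$ are transverse.

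Given indices $i_0,\dots,i_{t-1}$, apply the corresponding passages in turn to a path in $W^u(O)$ that crosses $R$. The final image meets $W^s(O)$. We obtain a point $z\in H(g',O)$ with $(g')^{jn'}z\in K_{i_j}$ for $0\le j<t$. The sets $K_i$ are at positive distance from each other, so $h(g',O)\ge(\log p)/n'$.
\end{proof}

\section{Gain and loss of entropy}\label{s:Gain}

We can now make the notion of a shortcut precise. Let $g_m$ be smooth diffeomorphisms converging to $g$ in the $C^1$ topology, with $g_m=g$ outside a compact set $V_m$. We say that the $g_m$ \emph{open shortcuts} if there exist a negligible set $Z$ for $g$, numbers $\delta_m\to0$, and integers $L_m,T_m\to\infty$ with $\limsup L_m/T_m<1$, such that:
\begin{itemize}
\item[(S1)] every point of $V_m$ belongs to a string of $T_m$ consecutive points of a $g$-orbit, all lying in $Z_{\delta_m}$;
\item[(S2)] $g_m$ has a passage $(K_m,L_m)$ from $Q$ to $Q$ such that $g_m^{j}K_m\subset V_m$ for some $0\le j<L_m$.
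\end{itemize}

\begin{proposition}\label{p:Gain}
If the $g_m$ open shortcuts, then for all large $m$, $g_m$ is a $C^\infty$ limit of diffeomorphisms $g'$ with $h(g',O)>h(g,O)$.
\end{proposition}

\begin{proof}
Choose $\eps>0$ such that
\begin{equation}\label{eq:Margin}
\limsup_{m\to\infty}\ hL_m/T_m<h-\eps.
\end{equation}
Take $\delta$ from Proposition~\ref{p:Linger}, then $R$, $A$, $n_0$ from Proposition~\ref{p:Passages}, and then $N_1,N_2,\V$ from Lemma~\ref{l:Links}. None of these depend on $m$. Let $m$ be large, and put $L=L_m+N_1+N_2$. By (S2) and Lemma~\ref{l:Links}, $g_m$ has a passage $(K^*,L)$ from $R$ to $R$ with $g_m^{j^*}K^*\subset V_m$ for some $0\le j^*<L$. We call it the \emph{new passage}.

We first identify passages of $g$ that survive the perturbation. For $n\ge n_0$ let
\[ E_n:=(A\cap S^{-n}A)\setminus\bigcup_{j=0}^{n-1}S^{-j}\pi^{-1}Y_{T_m}(\delta). \]
Select $\lceil e^{hn}\hat\mu(E_n)\rceil$ of the passages that Proposition~\ref{p:Passages}c associates with $E_n$, and call them the \emph{old passages} of length $n$. We claim that each of them satisfies
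\begin{equation}\label{eq:Avoid}
g^jK\cap V_m=\emptyset\qquad\text{for }0\le j\le n.
\end{equation}
Indeed, suppose that $z\in K$ and $g^jz\in V_m$. By (S1), $j$ belongs to an interval of $T_m$ times at which the orbit of $z$ lies in $Z_{\delta_m}$. For large $m$ the square $R$ is disjoint from $Z_{\delta_m}$. Since $z,g^nz\in R$, this interval is contained in $(0,n)$. The point $\pi\bx$ with $\bx\in E_n$ that shadows $z$ therefore lies in $Z_\delta$ at all these times, once $\delta_m\le\delta/2$. This contradicts the definition of $E_n$, and proves \eqref{eq:Avoid}. In particular, the old passages are passages for $g_m$.

Next we count them. Let $a=\hat\mu(A)$ and $I=\lceil8a^{-2}e^{hL}\rceil$. By the Cauchy--Schwarz inequality and invariance,
\[ I^2a^2\le\int\Big(\sum_{i=1}^{I}\mathbf 1_A\circ S^{iL}\Big)^2d\hat\mu\le Ia+2I\sum_{i=1}^I\hat\mu(A\cap S^{-iL}A), \]
so the last sum is at least $3e^{hL}$. By Proposition~\ref{p:Linger}, the measures of the sets removed in defining $E_L,E_{2L},\dots,E_{IL}$ add up to at most
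\[ I^2L\,e^{-(h-\eps)T_m}=e^{hL}\cdot O\big(Le^{hL-(h-\eps)T_m}\big), \]
and this is $o(e^{hL})$ by \eqref{eq:Margin}. Hence, for large $m$,
\begin{equation}\label{eq:Count}
\sum_{i=1}^I\hat\mu(E_{iL})\ge2e^{hL}.
\end{equation}

Define a \emph{block} to be the concatenation, for $g_m$, of an old passage of length $iL$, $1\le i\le I$, with the new passage. Distinct blocks are disjoint. This is clear if they have the same $i$. If they have indices $i<i'$, then at time $iL+j^*<i'L$ the points of the first block lie in $V_m$, and by \eqref{eq:Avoid} those of the second do not. Writing $|B|$ for the length of a block $B$, we obtain from \eqref{eq:Count} that
\[ \sum_Be^{-h|B|}\ \ge\ e^{-hL}\sum_{i=1}^I\hat\mu(E_{iL})\ \ge\ 2. \]

The concatenations of $t$ blocks are pairwise disjoint, as one sees by looking at the first block in which two of them differ. Their weights $e^{-h\cdot\text{length}}$ add up to at least $2^t$, and their lengths take at most $t(I+1)$ values. So for some $n$ there are at least
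\[ \frac{2^t}{t(I+1)}\,e^{hn} \]
of them with length $n$. For large $t$ this exceeds $e^{h(n+N_1+N_2)}$, and Lemma~\ref{l:Horseshoe} completes the proof.
\end{proof}

\section{Construction of shortcuts}\label{s:Construction}

We fix a smooth function $\omega:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. We say that a saddle $O$ has a \emph{trapped branch} if some component of $W^u(O)\setminus O$ lies in the basin of a hyperbolic periodic sink. This is a $C^1$-open condition, as it can be checked on a compact fundamental domain.

\subsection{Coordinates along a band}

\begin{lemma}\label{l:Coordinates}
Suppose that a saddle $O$ of $f\in\Diff^\infty(M)$ has a band. Then there exist a linear chart, an interval $J=(y_-,2)$ with $y_->1$, an open set $W\subset D$ containing $\{0\}\times J$, and an integer $N$, such that:
\begin{enumerate}[a.]
\item if $(x,y)\in D$ and $|\lambda^jy|\le2$, then $f^i(x,y)\notin W$ for $0\le i<kj$;
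\item $f^i(W)\cap W=\emptyset$ for $1\le i\le N$, and $f^N(W)\subset Q$;
\item writing $f^N=(\xi,u)$ on $W$, the functions $(u,y)$ are coordinates identifying $W$ with $(-\eta,\eta)\times J$ for some $\eta>0$, and $C^{-1}|x|\le|u|\le C|x|$ for some constant $C$;
\item if $O$ has a trapped branch, then $F:=[-2,2]\times[-2,-2/\lambda]$ lies in the basin of a sink.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\rho(O)$ is irrational, the eigenvalues are non-resonant. By Sternberg's theorem \cite{Sternberg}, $f^{k/2}$ is linear and diagonal in smooth coordinates on a neighbourhood $U$ of a point of $O$. We take $U$ disjoint from $f^i(U)$ for $0<i<k/2$. Some iterate of the common arc of $W^s(O)$ and $W^u(O)$ lies on the vertical axis, as close to the origin as we wish. Shortening it, and orienting and rescaling the axes, we may assume that $D\subset U$ and that the arc is $\{0\}\times\bar J$, with $y_->\max(1,2\lambda^{-1/2})$. The points $f^i(x,y)$ in part~a either lie outside $D$ or have second coordinate at most $2\lambda^{-1/2}$ in modulus. So part~a holds for any $W\subset[-2,2]\times J$.

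If there is a trapped branch, one of its images contains a half of the vertical axis. This must be the lower half, since the upper half contains homoclinic points. Rescaling $x$ then gives part~d.

Now choose $N$ so that $f^N$ sends the arc into $(-1,1)\times\{0\}$. As the point $(0,2)$ is not periodic, we can increase $y_-$ so that the arc is disjoint from its first $N$ images. On the arc we have $u=0$, so $\partial_yu=0$ and hence $\partial_xu\ne0$. Parts b and c follow on taking $\eta$ small.
\end{proof}

Let $\theta$ be a compactly supported diffeomorphism of $W$, extended by the identity. By part~a, $f\circ\theta$ and $f$ agree along the orbit segments described there, so the linear chart is also a linear chart for $f\circ\theta$. By part~b, $(f\circ\theta)^N=f^N\circ\theta$ on $W$.

For small $\psi\in C_c^\infty(J)$ we define, in the coordinates $(u,y)$,
\[ \theta_\psi(u,y):=\big(u+\omega(2u/\eta)\psi(y),\,y\big),\qquad f_\psi:=f\circ\theta_\psi. \]
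Then $f_\psi\to f$ in $C^\infty$ as $\psi\to0$ in $C^\infty$. For $z=(u,y)\in W$ with $|u|\le\eta/4$ we have, in the linear chart,
\begin{equation}\label{eq:Return}
f_\psi^{N+kj}(z)=\big(\sigma^j\,\xi(\theta_\psi z),\ \lambda^j(u+\psi(y))\big)\qquad\text{if }j\ge0\text{ and }\lambda^j|u+\psi(y)|\le2,
\end{equation}
and the orbit does not visit $W$ at the intermediate times.

\subsection{A strongly dissipative saddle}

Our first use of \eqref{eq:Return} is a version of the usual rescaling of return maps to one-dimensional maps \cite{PT,GTS07}.

\begin{proposition}\label{p:Dissipative}
Suppose that a saddle $O$ of $f\in\Diff^\infty(M)$ has a band and that $\rho(O)>1$. Let $\rho_0>0$. Then $f$ is a $C^\infty$ limit of diffeomorphisms having a saddle $O'\ne O$ which is related to $O$, has a trapped branch and a homoclinic tangency, and satisfies $\rho(O')>\rho_0$.
\end{proposition}

\begin{proof}
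Choose points $a_1<a_2<a_3<a_4<a_5$ in $J$ and a function $\phi\in C_c^\infty(J)$ with $|\phi|<2$ such that:
\begin{itemize}
\item $\phi'>0$ on $[a_1,a_3]$, the only fixed points in this interval are $a_1$ and $a_2$, $\phi'(a_1)<1<\phi'(a_2)$, and $\phi(a_3)>a_5$;
\item $\phi$ has a strict local maximum at $a_4$, with $\phi(a_4)=a_2$;
\item $\phi(a_5)=0$ and $\phi'(a_5)\ne0$.
\end{itemize}
Let $I$ be a small closed interval around $a_4$. Let $(\phi_t)_{|t|\le t_0}$ be a smooth family that equals $\phi+t$ on $I$ and equals $\phi$ outside a compact subset of $(a_3,a_5)$. We take $t_0>0$ so small that $|\phi_t|<2$, and $\phi_t<a_2$ at the endpoints of $I$, for all $t$.

Since $\rho(O)>1$, we can fix $\tau\in(\sigma,\lambda^{-1})$. Let $\psi=\lambda^{-n}\phi_t$, and rescale the linear chart by $x=\tau^nX$. By \eqref{eq:Return}, for large $n$ the map $G:=f_\psi^{N+kn}$ is given by
\[ G(X,y)=\big((\sigma/\tau)^n\,\xi\circ\theta_\psi(\tau^nX,y),\ \phi_t(y)+\lambda^nu(\tau^nX,y)\big), \]
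for $|X|\le1$ and $y$ in any fixed compact subinterval of $J$. As $u$ is $x$ times a smooth function and $\lambda\tau<1$, $G$ converges in $C^2$, uniformly in $t$, to $(X,y)\mapsto(0,\phi_t(y))$ as $n\to\infty$.

The limit map has a sink at $(0,a_1)$. It also has a hyperbolic fixed point at $(0,a_2)$, with eigenvalues $0$ and $\phi'(a_2)$, a horizontal local stable manifold and a vertical local unstable manifold. Hyperbolic fixed points and their local invariant manifolds vary continuously with the map, whether or not it is invertible. So for large $n$, $G$ has a sink near $(0,a_1)$ and a saddle fixed point $q$ near $(0,a_2)$. Let $O'$ be the orbit of $q$. Then $O'\neq O$, and $\rho(O')\to\infty$ as $n\to\infty$. Every point of $(a_1,a_2)$ converges to $a_1$ under $\phi$. Hence for large $n$ a fundamental domain of the lower branch of $W^u(q)$ lies in the basin of the sink, and this branch is trapped.

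The local stable manifold of $q$ is a graph $y=s(X)$ over a fixed interval around $0$, with $s\to a_2$ in $C^1$. It crosses $\{X=0\}\subset W^u(O)$ transversally. Finitely many iterates of $\phi|_{[a_2,a_3]}$ stretch a short interval to the right of $a_2$ diffeomorphically over $[a_2,\phi(a_3)]$. Thus $W^u(q)$ contains a graph $X=v(y)$ over an interval containing $I$ and a neighbourhood of $a_5$, with $v\to0$ in $C^1$. The curve $\Gamma(y):=G(v(y),y)$ lies in $W^u(q)$ and converges to $(0,\phi_t(y))$ in $C^1$. Near $y=a_5$ it crosses $\{y=0\}\subset W^s(O)$ transversally. So $O'$ is related to $O$.

Finally, for $y\in I$ let $\Delta_t(y)$ be the height of $\Gamma(y)$ above the graph of $s$. It is continuous in $(t,y)$ and converges uniformly to $\phi_t(y)-a_2$. For large $n$, therefore, $\max_I\Delta_t$ is negative at $t=-t_0$ and positive at $t=t_0$, while $\Delta_t<0$ at the endpoints of $I$ for all $t$. For some $t$ the maximum is zero and is attained at an interior point, which gives a homoclinic tangency of $O'$. Since $\psi\to0$ in $C^\infty$, this proves the proposition.
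\end{proof}

\subsection{Thin lanes}

We now come to the main construction. The estimates of Section~\ref{s:Gain} concern one fixed map $g$, so we must build infinitely many lanes into it at once.

\begin{proposition}\label{p:Shortcut}
Let $2\le r<\infty$. Suppose that a saddle $O$ of $f\in\Diff^\infty(M)$ has a band and a trapped branch, and that $\rho=\rho(O)>4r+3$. Then arbitrarily $C^\infty$-close to $f$ there is a diffeomorphism $g$ for which $O$ has a linear chart, together with smooth diffeomorphisms $g_m$ that converge to $g$ in $C^r$ and open shortcuts.
\end{proposition}

\begin{proof}
We use the coordinates of Lemma~\ref{l:Coordinates}. Throughout, $m$ is large and the $O(1)$ terms are independent of $m$. Put
\[ s:=2r+1,\qquad\beta_m:=\lambda^{-(2s+1)m}. \]
The hypothesis on $\rho$ says that $\sigma^m=o(\beta_m)$. Fix distinct points $y_*,y_*'\in J$, and let $y_m=y_*+1/m$ and $y_m'=y_*'+1/m$. Define
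\[ \psi(y):=\sum_{m\ge m_0}\Big[\lambda^{-m}y_m'\ \omega\big(m^3(y-y_m)\big)+\big(\beta_m-\lambda^{-m}(y-y_m')^2\big)\,\omega\big(m^3(y-y_m')\big)\Big]. \]
For large $m_0$ all the bumps have disjoint supports. Their amplitudes decay exponentially and their widths only polynomially, so $\psi\in C_c^\infty(J)$, and $\psi\to0$ in $C^\infty$ as $m_0\to\infty$. We fix a large $m_0$ and let $g:=f_\psi$. The set $F$ of Lemma~\ref{l:Coordinates}d then still lies in the basin of a sink of $g$.

In the coordinates $(u,y)$, let
\[ V_m:=\{|u|\le\lambda^{-2m},\ |y-y_m|\le\lambda^{-2m}\}. \]
Let us follow a point $z=(u,y)\in V_m$. Here $\psi(y)=\lambda^{-m}y_m'$, so by \eqref{eq:Return} its next visit to $W$ is the point $z':=g^{N+km}z$, which in the linear chart is
\[ z'=(x',\ y_m'+\lambda^mu),\qquad|x'|\le\sigma^m. \]
We have $|\lambda^mu|\le\lambda^{-m}\le\frac12m^{-3}$ and $|u(z')|\le C\sigma^m\le\beta_m/2$. Applying \eqref{eq:Return} again, the point $z'':=g^Nz'\in Q$ has a second coordinate $\zeta(z)$ satisfying
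\begin{equation}\label{eq:Height}
\big|\zeta(z)-(\beta_m-\lambda^mu^2)\big|\le\beta_m/2.
\end{equation}
The lane is the part of $V_m$ where $\zeta>0$.

\medskip
\emph{The negligible set.} Let $D^-:=[-2,2]\times[-2,0]$, let $\Xi$ be the union of the two axes of $D$, and let
\[ Z:=\bigcup_{i=0}^{k}g^i(D^-)\ \cup\ \overline{\bigcup_{i\ge0}g^i(F)}\ \cup\ \bigcup_{i=0}^{k+N}g^i(\Xi). \]
Under iteration of $g^k$, a point of $D^-$ off the horizontal axis stays in $D^-$ until it reaches $F$. So $Z$ contains the whole forward orbit of $D^-$. It is compact, and is contained in the union of $W^s(O)$, $W^u(O)$ and the basin of the sink. Hence $Z$ is negligible.

\medskip
\emph{Verification of (S1).} If an orbit stays in $D$ for $j$ consecutive applications of \eqref{eq:Linear}, then each of the corresponding points lies within $2\max(\sigma,\lambda^{-1})^{j/2}$ of $\Xi$. For $z\in V_m$, the points $z$ and $z'$ also lie within $o(1)$ of $\Xi$. It follows that the whole orbit from $z$ to $z''$ lies within $o(1)$ of $Z$, uniformly in $z$. So does any extension of it, backwards from $z$ or forwards from $z''$, by a run in $D$ whose length tends to infinity with $m$.

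If $\zeta(z)\le0$, then $z''\in D^-$ and the orbit remains in $Z$ from then on, so (S1) holds at $z$ for any $T_m$.

If $\zeta(z)>0$, then \eqref{eq:Height} gives
\[ \zeta(z)\le2\beta_m\qquad\text{and}\qquad|u|\le2\lambda^{-(s+1)m}. \]
By the first bound, $z''$ stays in $D$ for $(2s+1)m$ iterates of $g^k$. By the second and Lemma~\ref{l:Coordinates}c, $z$ stays in $D$ for at least $(s+1)m/\rho-O(1)$ iterates of $g^{-k}$. Adding the $2N+km$ steps from $z$ to $z''$, we obtain (S1) with
\begin{equation}\label{eq:T}
T_m=km\Big(\frac{s+1}{\rho}+2s+2\Big)-O(1).
\end{equation}

\medskip
\emph{Verification of (S2).} Let $\Omega(a,b):=b\,\omega(a)\omega(b)$, and define
\[ \Theta_m(u,y):=\Big(u+\lambda^{-sm}\,\Omega\big(\lambda^{2m}u,\lambda^{2m}(y-y_m)\big),\ y\Big),\qquad g_m:=g\circ\Theta_m. \]
The $C^r$ distance from $\Theta_m$ to the identity is $O(\lambda^{(2r-s)m})=O(\lambda^{-m})$. So $\Theta_m$ is a diffeomorphism supported in $V_m$, and $g_m\to g$ in $C^r$. As $y_*\neq y_*'$, the points $z'$ do not lie in $V_m$, and therefore
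\begin{equation}\label{eq:Perturbed}
g_m^{2N+km}=g^{2N+km}\circ\Theta_m\qquad\text{on }V_m.
\end{equation}

Let $j=sm/\rho+O(1)$ be the least integer with $C\sigma^j\le\frac14\lambda^{-sm}$. Any path crossing $Q$ has a subpath whose image $\gamma$ under $g_m^{kj}$ lies in
\[ \{|u|\le\tfrac14\lambda^{-sm},\ |y-y_m|\le\tfrac12\lambda^{-2m}\}\subset V_m \]
and joins the sides $y=y_m\pm\frac12\lambda^{-2m}$. At the two ends of $\gamma$, $\Theta_m$ adds $\pm\frac12\lambda^{-sm}$ to $u$. Hence, along $\Theta_m\gamma$, the coordinate $u$ takes both of the values $0$ and $\frac14\lambda^{-sm}$. By \eqref{eq:Height}, at the first of these points $\zeta\ge\beta_m/2$, and at the second
\[ \zeta\le\beta_m\big(\tfrac32-\tfrac1{16}\lambda^{2m}\big)\le-\beta_m/2. \]
By \eqref{eq:Perturbed}, the path $g_m^{2N+km}\gamma$ thus has a subpath crossing $[-1,1]\times[-\beta_m/2,\beta_m/2]$ in the linear chart. Let $j'=(2s+1)m+O(1)$ be the least integer with $\lambda^{j'}\beta_m\ge2$. A further subpath is mapped across $Q$ by $g_m^{kj'}$. This proves (S2), with $K_m=Q\cap g_m^{-kj}V_m$ and
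\begin{equation}\label{eq:L}
L_m=kj+2N+km+kj'=km\Big(\frac{s}{\rho}+2s+2\Big)+O(1).
\end{equation}
Comparing \eqref{eq:T} and \eqref{eq:L}, we see that $\lim L_m/T_m<1$.
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorem~\ref{t:Class}]
Suppose that $h(\cdot,O)$ is constant on a $C^\infty$ neighbourhood $\U$ of $f$. We may assume that $\U\subset\Diff^\infty(M)$ is open in the $C^r$ topology, for some finite $r\ge2$.

By Proposition~\ref{p:Band}, $O$ has a band for some map in $\U$. Its dissipation ratio is irrational, so is not $1$. Passing to inverses preserves the $C^r$ topology, bands and the entropy of classes, and replaces $\rho(O)$ by its reciprocal. We may therefore assume that $\rho(O)>1$.

Proposition~\ref{p:Dissipative} now gives a map in $\U$ with a saddle $O'\ne O$ that is related to $O$, has a trapped branch, satisfies $\rho(O')>4r+3$, and has a homoclinic tangency. The first three properties persist on a $C^r$-open neighbourhood $\U'\subset\U$ of this map. On $\U'$ the function $h(\cdot,O')=h(\cdot,O)$ is a positive constant.

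By Proposition~\ref{p:Band} again, $O'$ has a band for some map in $\U'$. By Proposition~\ref{p:Shortcut}, there are then $g\in\U'$ and $g_m\in\U'$ such that the $g_m$ open shortcuts for $g$ and $O'$. Proposition~\ref{p:Gain} provides $g'\in\U'$ with $h(g',O')>h(g,O')$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Top}]
Let $O$ be the saddle, and let $2\le r\le\infty$ be such that $f$ has large entropy in class $C^r$. By Theorem~\ref{t:Large}, on some open neighbourhood of $f$ in $\Diff^r(M)$ the measure of maximal entropy is unique, and $\htop$ is continuous and equal to $h(\cdot,O)$. Let $\NN$ be the intersection of this neighbourhood with the open set of Theorem~\ref{t:Tangencies}a. Then $f\in\overline\NN$. Every non-empty open subset of $\NN$ contains a smooth map for which $O$ has a homoclinic tangency, using Proposition~\ref{p:Band} when $r$ is finite. By Theorem~\ref{t:Class}, $\htop$ is not constant on that subset.
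\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Open}]
We use the classical first tangency of a horseshoe \cite[Chapter~5]{PT}. Start from the time-$t$ map of a Morse--Smale gradient flow on $M$, with $t$ so small that all its multipliers are less than $3$. Inside a trapping disc around a sink, replace it by Smale's horseshoe map, with two affine branches of expansion $3$, a sink in one cap, and the fold lying in the other cap. Let $O$ be the saddle at the corner of the horseshoe, whose stable manifold bounds the basin of the sink. Modify the map on the second cap so that the tip of the outermost arc of the fold, which belongs to $W^u(O)$, is brought to touch $W^s(O)$ from the side of the basin. The rest of the fold still falls into the sink.

The resulting smooth map $f$ has a homoclinic tangency. Its non-wandering set consists of the horseshoe, the orbit of tangency and finitely many fixed points. Hence $\htop(f)=\log2$, the measure of maximal entropy is unique and related to $O$, and $\Lambda(f)=\log3<2\log 2$. So Theorem~\ref{t:Top} applies for every $2\le r\le\infty$, and gives us $\NN$.

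Every non-empty open subset of $\NN$ contains a connected one, on which $\htop$ is continuous and non-constant. Entropy is constant near an entropically stable map, so part~a follows.

Each level set of $\htop$ is closed in $\NN$ and has empty interior. Hence $e^{\htop}$ is algebraic only on a meagre subset of $\NN$. On the other hand, an almost conjugacy preserves the entropy of the measure of maximal entropy. By the existence of Markov partitions, the entropy of an Axiom A diffeomorphism, or of any of its basic sets, is the logarithm of an algebraic number. This proves part~b.
\end{proof}

\appendix
\section{Deferred proofs}

\subsection{Proof of Proposition~\ref{p:Band}}

\begin{proof}
We use one local perturbation repeatedly. Take short arcs of $W^u(O)$ and $W^s(O)$ through a point of tangency. Choose a small disc around this point that is disjoint from the backward iterates of the first arc and from the forward iterates of the second. If we precompose the map with a diffeomorphism $\theta$ supported in the disc, then the first arc remains in $W^u(O)$, and the $\theta$-preimage of the second lies in $W^s(O)$. The arcs depend continuously on the map in the $C^r$ topology, and the same disc serves for all nearby maps.

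Consequently, if a tangency or a common arc is broken by a $C^r$-small perturbation to a smooth map, then the tangency, or a shorter common arc, can be restored by a smooth $\theta$ that is $C^r$-close to the identity. This does not affect the eigenvalues of $O$.

In particular we may assume that $f$ is smooth. By Theorem~\ref{t:Tangencies}b, after a $C^r$-small perturbation the two arcs are graphs over a coordinate $t$ whose difference vanishes to order greater than $r$ at $t=0$. Multiplying this difference by a cut-off function at scale $\eta$ gives a function whose $C^r$ norm tends to zero with $\eta$. So a $C^r$-small $\theta$ makes the arcs coincide near $t=0$. Finally, we perturb to a smooth map with $\rho(O)$ irrational, and restore the common arc.
\end{proof}

\subsection{Proof of Proposition~\ref{p:Passages}}

We use Pesin's Lyapunov charts \cite[Theorem~S.3.1]{KM}, with the maximum norm on $\R^2$. Let $\chi^s<0<\chi^u$ be the Lyapunov exponents of $\mu$. For every small $\eps>0$ there exist a constant $C_0$ and, on an invariant set of full measure, a measurable function $\ell\ge1$ with $\ell(g^{\pm1}p)\le e^\eps\ell(p)$, and measurable linear isomorphisms $C_p:\R^2\to T_pM$ sending the two axes to the stable and unstable directions, with the following properties. On the square $\{\|v\|\le1/\ell(p)\}$, the chart $\Psi_p:=\exp_p\circ\, C_p$ satisfies
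\[ \ell(p)^{-1}\|v-v'\|\le d(\Psi_pv,\Psi_pv')\le C_0\|v-v'\|. \]
On the same square, $\Psi_{gp}^{-1}\circ g\circ\Psi_p$ fixes $0$ and differs by an $\eps$-Lipschitz map from $\diag(a_p,b_p)$, where $\log|a_p|$ and $\log|b_p|$ lie within $\eps$ of $\chi^s$ and $\chi^u$ respectively.

\begin{proof}[Proof of Proposition~\ref{p:Passages}]
Let $\kappa$ be as in Theorem~\ref{t:Coding}a. Choose $\gamma\in[\kappa,1)$ close to $1$, and then $\eps$ so small that
\begin{equation}\label{eq:Rates}
|a_p|+3\eps\le\gamma,\qquad|b_p|-3\eps\ge\gamma^{-1},\qquad e^{-2\eps}\ge\gamma.
\end{equation}
By Lusin's theorem there is a compact set $P$ of positive measure on which $\ell\le\ell_0$ and $p\mapsto C_p$ is continuous. Choose a point $z_0\in P\setminus Z$ in the support of $\mu|_P$, whose Pesin manifolds are accumulated by those of $O$ as in Section~\ref{s:Setup}. Put $c_0=1/(4\ell_0^2)$, and for small $\tau>0$ let
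\[ R:=\Psi_{z_0}([-\tau,\tau]^2),\qquad(v_1,v_2):=\tau^{-1}\Psi_{z_0}^{-1}. \]
The Pesin manifolds of $z_0$ are tangent to the axes, so parts a and b hold if $\tau$ is small. We also require that $\tau\le1/(2\ell_0)$, $8C_0\tau\le c_0$ and $4C_0\tau\le\delta$.

Let $P'$ be the intersection of $P$ with a ball around $z_0$ whose radius is very small compared with $\tau$. Suppose that $p,g^np\in P'$ with $n\ge2$. For $0\le j\le n$ write $[j]:=\min(j,n-j)$, so that $\ell(g^jp)\le\ell_0\gamma^{-[j]/2}$. We use the charts $\Phi_0=\Phi_n=\Psi_{z_0}$ and $\Phi_j=\Psi_{g^jp}$ for $0<j<n$, each on the square $\{\|v\|\le\gamma^{[j]/2}/(2\ell_0)\}$. The image of $\Phi_j$ contains the ball of radius $c_0\gamma^{[j]}$ around $g^jp$.

The changes of chart between $\Psi_{z_0}$ and $\Psi_{p'}$, for $p'\in P'$, are as $C^1$-close to the identity as we wish. We can therefore fix $P'$, independently of $p$ and $n$, so that
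\begin{equation}\label{eq:Charts}
\Phi_{j+1}^{-1}\circ g\circ\Phi_j=\diag(a_{g^jp},b_{g^jp})+e_j,\qquad\Lip(e_j)\le2\eps,\qquad\|e_j(0)\|\le\eps\tau\gamma^{[j]}.
\end{equation}
We draw two conclusions from this.

\medskip
\emph{A passage.} Let $\tau_j=\tau\gamma^{[j]}$ and $B_j=[-\tau_j,\tau_j]^2$. On $B_j$ we have $\|e_j\|\le3\eps\tau_j$. By \eqref{eq:Rates}, on $B_j$ the first coordinate of the map \eqref{eq:Charts} has modulus at most $\gamma\tau_j\le\tau_{j+1}$. On the two horizontal sides of $B_j$, its second coordinate has opposite signs and modulus at least $\tau_j/\gamma\ge\tau_{j+1}$. So every path crossing $B_j$ has a subpath whose image crosses $B_{j+1}$. Hence
\[ K(p):=\{z:g^jz\in\Phi_j(B_j)\text{ for }0\le j\le n\} \]
defines a passage of length $n$ from $R$ to $R$, with $g^nK(p)\subset R$ and
\begin{equation}\label{eq:Shadow}
d(g^jz,g^jp)\le2C_0\tau\gamma^{[j]}\le\delta/2\qquad\text{for }z\in K(p),\ 0\le j\le n.
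\end{equation}

\medskip
\emph{Uniqueness of shadowing.} There is at most one point $z$ such that
\begin{equation}\label{eq:Unique}
d(g^{in+j}z,g^jp)\le c_0\gamma^{[j]}\qquad\text{for all }i\in\Z,\ 0\le j\le n.
\end{equation}
Indeed, read the orbits of two distinct such points in the charts $\Phi_j$, repeated periodically. Their differences form a bounded sequence of non-zero vectors $\Delta_t=(\Delta_t^1,\Delta_t^2)$, $t\in\Z$. If $|\Delta_t^2|\ge|\Delta_t^1|$ for some $t$, then by \eqref{eq:Rates} and \eqref{eq:Charts} this persists at all later times, and the norm grows by a factor of at least $\gamma^{-1}$ at each step. Otherwise $\|\Delta_{t+1}\|=|\Delta^1_{t+1}|\le\gamma\|\Delta_t\|$ for all $t\in\Z$. Both cases contradict boundedness.

\medskip
We can now prove part c. Choose $n_1$ with $C_\pi\kappa^{n_1}\le c_0/2$. Since $\mu(P')>0$, there is a word $b$ such that
\[ A:=\{\bx\in\pi^{-1}P':x_{-n_1}\dots x_{n_1}=b\} \]
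has positive measure. Let $n\ge n_0:=2n_1+2$ and $E\subset A\cap S^{-n}A$. Every $\bx\in E$ has $x_0=x_n$. By Theorem~\ref{t:Coding}c, at least $e^{hn}\hat\mu(E)$ different words $x_0\dots x_{n-1}$ therefore occur among the points of $E$. Choose one point $\bx\in E$ for each word. In view of \eqref{eq:Shadow}, it remains to show that the sets $K(\pi\bx)$ are pairwise disjoint.

Suppose that $\bx$ and $\bx'$ have different words $w$ and $w'$, and that $K(p)\cap K(p')\ne\emptyset$, where $p=\pi\bx$ and $p'=\pi\bx'$. By \eqref{eq:Shadow},
\[ d(g^jp,g^jp')\le4C_0\tau\gamma^{[j]}\le\tfrac12c_0\gamma^{[j]}\qquad\text{for }0\le j\le n. \]
Let $\by$ be any bi-infinite concatenation of $w$ and $w'$, with a word beginning at position $0$. Then $\by\in\Sigma^\#$. As both $\bx$ and $\bx'$ display $b$ around positions $0$ and $n$, each $S^{in}\by$ agrees with $\bx$ or with $\bx'$ on $[-n_1,n+n_1]$. So $g^{in+j}\pi\by$ lies within $C_\pi\kappa^{n_1+[j]}\le\frac12c_0\gamma^{[j]}$ of $g^jp$ or of $g^jp'$. It follows that $\pi\by$ satisfies \eqref{eq:Unique}. All these infinitely many sequences $\by$ thus have the same image under $\pi$, contradicting Theorem~\ref{t:Coding}b.
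\end{proof}

\end{document}
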